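\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{A lower bound for $\max_\alpha\prod_{j=1}^n|2\sin\pi a_j\alpha|$\\ with distinct frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1959, Erd\H{o}s and Szekeres asked how small
$$\max_{\alpha}\prod_{j=1}^n|2\sin\pi a_j\alpha|$$
can be for positive integers $a_1,\dots,a_n$. Belov and Konyagin made it as small as $\exp(O(\log^4n))$, using repeated frequencies. The best general lower bound in the literature is $2\sqrt n$. We prove that for distinct frequencies of arbitrary size the maximum is at least
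$$\exp\exp\big((\log n)^{1/2-o(1)}\big).$$
In particular, the problems with and without repetitions have different orders of growth.
\end{abstract}

\section{Introduction}
This paper is about the quantity
\begin{equation*}
M(a_1,\dots,a_n):=\max_{\alpha\in\R}\prod_{j=1}^n|2\sin\pi a_j\alpha|=\max_{|z|=1}\prod_{j=1}^n|1-z^{a_j}|,
\end{equation*}
where the $a_j$ are positive integers. We write $f(n)$ for its infimum over all choices of $a_1,\dots,a_n$, and $f_*(n)$ for its infimum over $a_1<\dots<a_n$.

Two lines of research on these products start from the paper \cite{ES} of Erd\H{o}s and Szekeres. The first concerns the Sudler product, where $a_j=j$ and $\alpha$ is fixed. Here Verschueren \cite{Ve} and Grepstad, Kaltenb\"ock and Neum\"uller \cite{GKN} found that the product stays away from zero at the golden ratio, and much more has been learned since (see e.g.\ \cite{ATZ}).

The second line concerns the growth of $f(n)$ and $f_*(n)$. Erd\H{o}s and Szekeres gave the lower bound $f(n)\ge\sqrt{2n}$, which Tang \cite{Ta} recently raised to $2\sqrt n$. Upper bounds by Atkinson \cite{At}, Odlyzko \cite{Od} and Kolountzakis \cite{Ko} led to the estimate
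\begin{equation}\label{eq:BK}
\log f(n)\ll\log^4 n
\end{equation}
of Belov and Konyagin \cite{BK}. For distinct frequencies one has
\begin{equation}\label{eq:upper}
\log f_*(n)\ll\sqrt n\log n,
\end{equation}
as is seen from Hadamard's inequality for the Vandermonde determinant $\prod_{i<j}(z^{2^j}-z^{2^i})$. Bell, Borwein and Richmond \cite{BBR} obtained lower bounds for special sequences. Bourgain and Chang \cite{BC} did so for sets which nearly fill an interval $[1,N]$, and for sets with a large dissociated subset. We know of no lower bound for $f_*(n)$ in the literature which grows faster than a power of $n$.

Our result is the following.
\begin{thm}\label{thm:main}
For all sufficiently large $n$ we have
\begin{equation*}
\log f_*(n)\ge\exp\left(\frac{\sqrt{\log n}}{(\log\log n)^{45}}\right).
\end{equation*}
More generally, if $1\le r\le(\log n)^{1/100}$ and no value occurs more than $r$ times among $a_1,\dots,a_n$, then
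\begin{equation*}
\log M(a_1,\dots,a_n)\ge\exp\left(\frac{\sqrt{\log n}}{(r\log\log n)^{45}}\right).
\end{equation*}
\end{thm}
Thus $\log f_*(n)$ exceeds every fixed power of $\log n$, in contrast with \eqref{eq:BK}. The theorem does not determine the order of $\log f_*(n)$, and it gives no new bound for $f(n)$ (see Section~\ref{sec:remarks}).

The problem is related to Chowla's cosine problem, for which Bedert \cite{Be1} and Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} have proved polynomial bounds. Those results concern coefficients from a fixed finite set. The Fourier coefficients of the logarithm of a sine product are divisor sums, which can take many values and can be large. Controlling them is a main part of our task.

\subsection{Notation and tools}
Implied constants are absolute. We put $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function. For $\varphi\in\ell^2(\Z)$ let $\wh\varphi(\alpha)=\sum_m\varphi(m)e(-m\alpha)$. On a finite abelian group $\Gamma$, whose dual we write additively, we use
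$$\wh u(\xi)=\E\,u\overline\xi,\qquad\|u\|_p^p=\E|u|^p,\qquad\|u\|_W=\sum_\xi|\wh u(\xi)|.$$
In both settings we write $\varphi\preceq\psi$, and call $\psi$ a \emph{majorant} of $\varphi$, if $|\wh\varphi|\le\wh\psi$ almost everywhere.

Elements $x_1,\dots,x_J$ of an abelian group are \emph{dissociated} if $\sum\epsilon_jx_j=0$ with $\epsilon_j\in\{0,\pm1\}$ forces every $\epsilon_j$ to vanish. We quote three results. The first two can be found in \cite[Chapters 2 and 4]{TV}.
\begin{thm}[Rudin]\label{thm:rudin}
For dissociated characters $\xi_j$ of a finite abelian group, complex numbers $c_j$ and $p\ge2$, we have $\|\sum c_j\xi_j\|_p\ll\sqrt p\,(\sum|c_j|^2)^{1/2}$. By duality, every function $u$ satisfies
$$\sum_j|\wh u(\xi_j)|^2\ll p\,\|u\|_{p/(p-1)}^2.$$
\end{thm}
\begin{thm}[Balog--Szemer\'edi--Gowers]\label{thm:bsg}
Let $X\ge2$. If $a+b=c+d$ has at least $|A|^3/X$ solutions in a finite set $A\subset\Z$, then some $A'\subset A$ satisfies $|A'|\ge X^{-O(1)}|A|$ and $|A'+A'|\le X^{O(1)}|A'|$.
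\end{thm}
A \emph{convex progression} of dimension $s$ is a set $\chi(Q\cap\Z^s)$, where $Q\subset\R^s$ is a symmetric convex body and $\chi:\Z^s\to\Z$ is a homomorphism. The third result is the main theorem of \cite{Ra}, for the group $\Z$.
\begin{thm}[Raghavan]\label{thm:rag}
Let $A\subset\Z$ be finite with $|A+A|\le X|A|$, where $X\ge3$. For some $\omega\ll\log X\log\log X$, the set $A$ is covered by at most $e^\omega$ translates of a convex progression of dimension at most $\omega$ and size at most $e^\omega|A|$.
\end{thm}

\section{Strategy}\label{sec:strategy}
Throughout, $n$ is large and $a_1,\dots,a_n$, $r$ are as in Theorem~\ref{thm:main}. We set
\begin{gather*}
\ell=r\log\log n,\qquad\lambda=\ell^{-45}\sqrt{\log n},\\
K=2e^\lambda,\qquad D=e^{\lambda\ell^2},\qquad R=\ell^3,\qquad N=\lceil D^{R^{28}}\rceil.
\end{gather*}
These parameters satisfy
\begin{equation}\label{eq:sizes}
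\lambda\ge(\log n)^{1/25}\ge\ell,\qquad\log N\asymp\lambda\ell^{86},\qquad\log n=\lambda^2\ell^{90}.
\end{equation}
We argue by contradiction, and assume until the end of Section~\ref{sec:proofs} that
\begin{equation}\label{eq:assume}
2\log M(a_1,\dots,a_n)\le K.
\end{equation}
For $m\in\Q$ let $F(m)$ be the number of $j$ with $a_j=|m|$. Then $0\le F\le r$ and $\sum_mF(m)=2n$. M\"obius inversion turns \eqref{eq:assume} into a majorant of $F$.
\begin{lem}\label{lem:H}
There is a function $H$ on $\Z$ such that $F\preceq H$, $H(0)\le K^2$ and
\begin{equation}\label{eq:H}
|H(m)|\le1+\sum_{d\ge1}\frac{\tau(d)}dF(m/d)\qquad(m\ne0).
\end{equation}
\end{lem}
The sum in \eqref{eq:H} may be large for some $m$. We shall find a direction in which it is always small, and in which $F$ is still fairly dense.
\begin{lem}\label{lem:line}
There are integers $x$ and $z\ne0$ such that $F(x+kz)\ne0$ for at least $N/D$ integers $k\in[0,N)$, and $|H(kz)|\le R$ for $1\le|k|\le N$.
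\end{lem}
On the other hand, a finitely supported integer-valued function cannot have such a majorant. The next statement is independent of \eqref{eq:assume}.
\begin{lem}\label{lem:nomajorant}
Let $D$ be sufficiently large, let $\log\log D\le R\le\log D$, and let $N\ge D^{R^{28}}$ be an integer. Suppose that $\Phi:\Z\to\Z$ has finite support and is nonzero at $N/D$ or more points of $[0,N)$. If $\Phi\preceq\Psi$ and $\Psi(0)\le D$, then $|\Psi(k)|>R$ for some $k$ with $1\le|k|\le N$.
\end{lem}
The functions $\Phi(k)=F(x+kz)$ and $\Psi(k)=H(kz)$ will then give the contradiction. Lemmas~\ref{lem:line} and \ref{lem:nomajorant} both rest on Lemma~\ref{lem:super}. It says that if a positive definite function is small away from the origin, then many test functions together detect little more of its Fourier mass than a single one is allowed to.

Several ideas come from earlier work. Dissociated sets were applied to this problem by Bourgain and Chang \cite{BC}. Bedert \cite{Be2} combines them with M\"obius inversion and $L^1$ bounds in his work on sum-free sets. In the proof of Lemma~\ref{lem:nomajorant}, the collection of Fourier mass scale by scale and the discrete continuity argument follow ideas of Green and Konyagin \cite{GK} and Green and Sanders \cite{GS}, and we use Chang's lemma \cite{Ch}.

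\section{Majorants}
Define $g(0)=K$ and
$$g(m)=\sum_{d\ge1}\frac{F(m/d)}d\qquad(m\in\Z\setminus\{0\}).$$
Clearly $g\ge F\ge0$. The Fourier series of $\log|2\sin\pi\alpha|$ and \eqref{eq:assume} give
\begin{equation}\label{eq:ghat}
\wh g(\alpha)=K-2\sum_{j=1}^n\log|2\sin\pi a_j\alpha|\ge0,\qquad\|\wh g\|_{L^2}\le K+2n\le3n.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:H}]
Let $c(k)=\sum_{d\mid k,\,d\le n^3}\mu(d)$. Then $c(1)=1$, $c(k)=0$ for $1<k\le n^3$, and $|c(k)|\le\tau(k)$. Hence
$$\sum_{d\le n^3}\frac{\mu(d)}d\big(\wh g(d\alpha)-K\big)=\wh F(\alpha)+\wh E(\alpha),\qquad E(m)=\sum_{k>n^3}\frac{c(k)}kF(m/k),$$
and $\|E\|_{\ell^2}\le2n(\sum_{k>n^3}\tau(k)^2k^{-2})^{1/2}\le1$. Define $H$ by
$$\wh H(\alpha)=\sum_{d\le n^3}\frac{\wh g(d\alpha)+K}d+|\wh E(\alpha)|.$$
Then $F\preceq H$. The Fourier coefficients of $|\wh E|$ have modulus at most $1$. This gives \eqref{eq:H}, as well as $H(0)\le2K(1+3\log n)+1\le K^2$.
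\end{proof}

We next restrict to residue classes. For integers $x$ and $b\ne0$, the function $k\mapsto\varphi(x+bk)$ has Fourier transform
\begin{equation}\label{eq:restrict}
\beta\longmapsto\frac1{|b|}\sum_{\alpha\in\R/\Z:\ b\alpha=\beta}\wh\varphi(\alpha)e(x\alpha).
\end{equation}
So $\varphi\preceq\psi$ implies $\varphi(x+b\,\cdot)\preceq\psi(b\,\cdot)$. For $g$, many classes can be majorised at once.
\begin{lem}\label{lem:classes}
Let $x_1,\dots,x_J\in\Z$ be dissociated modulo $b\ge1$, and put $g_j(k)=g(x_j+bk)$. There is a function $h$ on $\Z$ with $|h(k)-g(bk)|\le1$ for all $k$, such that
\begin{equation}\label{eq:square}
g_j\preceq h\quad(1\le j\le J),\qquad\Big(\sum_j|\wh g_j|^2\Big)^{1/2}\ll\sqrt{\log n}\;\wh h.
\end{equation}
\end{lem}
\begin{proof}
Let $I_p(\beta)$ be the $L^p$ norm of $\wh g$ for the uniform probability measure on $\{\alpha:b\alpha=\beta\}$, and define $h$ by $\wh h=I_1+n^{-2}I_2$. By \eqref{eq:ghat} and \eqref{eq:restrict}, $I_1$ is the Fourier transform of $g(b\,\cdot)$, we have $|\wh g_j|\le I_1$, and $\int I_2\le3n$. This proves all but the last assertion.

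The set $\{\alpha:b\alpha=\beta\}$ is a coset of a cyclic group of order $b$. On it, the functions $e(x_j\alpha)$ are unimodular multiples of dissociated characters. Theorem~\ref{thm:rudin} with $p=\log n$ and H\"older's inequality give
$$\Big(\sum_j|\wh g_j|^2\Big)^{1/2}\ll\sqrt p\,I_1^{1-2/p}I_2^{2/p}\le\sqrt p\,n^{4/p}\,\wh h\ll\sqrt{\log n}\;\wh h.\qedhere$$
\end{proof}

Dissociated elements will be supplied by the following observation.
\begin{lem}\label{lem:denom}
Consider a set of rationals with denominators at most $Y$, where $Y\ge2$. If $y$ primes divide at least one of the denominators, then the set contains at least $y/\log_2Y$ elements which are dissociated modulo $1$.
\end{lem}
\begin{proof}
For as long as possible, choose an element whose denominator has a prime factor dividing none of the denominators chosen before. Each choice uses up at most $\log_2Y$ primes. In a nontrivial combination with coefficients $0,\pm1$, the new prime of the last element involved divides the denominator of the sum.
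\end{proof}

\begin{lem}\label{lem:pointwise}
Let $m$ be a nonzero integer.
\begin{enumerate}[label=(\roman*)]
\item We have $g(m)\ll r\lambda$.
\item If the integers $d\le D$ with $F(m/d)\ne0$ have at most $\log^5n$ distinct prime factors altogether, then $|H(m)|\le R$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\tau(d)\le2\sqrt d$, the terms with $d>n^2$ contribute at most $4$ to $g(m)$ and to the sum in \eqref{eq:H}. Let $\mathcal P$ be the set of primes dividing some $d\le n^2$ with $F(m/d)\ne0$. Apply Lemma~\ref{lem:denom} to the numbers $1/d$. We obtain points $x_1,\dots,x_J$ of $\supp F$ which are dissociated modulo $|m|$, with $J\gg|\mathcal P|/\log n$. By Lemma~\ref{lem:classes},
$$J\le\sum_jg_j(0)\le\int\sum_j|\wh g_j|\ll K\sqrt{J\log n}.$$
Hence $|\mathcal P|\ll K^2\log^2n$, and so $|\mathcal P|$ is less than the number of primes up to $K^4$. Mertens' theorem now gives
$$g(m)\le4+r\prod_{p\le K^4}(1-1/p)^{-1}\ll r\lambda.$$

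For (ii), note that $p^{1/\lambda}\ll1$ when $p\le K^4$. The terms of \eqref{eq:H} with $D<d\le n^2$ therefore contribute at most
$$rD^{-1/\lambda}\prod_{p\le K^4}\big(1-p^{1/\lambda-1}\big)^{-2}\le re^{-\ell^2}\lambda^{O(1)}\le1.$$
By the hypothesis and Mertens' theorem, the terms with $d\le D$ contribute $O(r(\log\log n)^2)=o(R)$.
\end{proof}

Finally, we explain how to pass to a finite group. Let $\theta:\Z^t\to\Z$ be a homomorphism, let $Y\ge2X$ be positive integers, and identify $\Gamma=(\Z/Y\Z)^t$ with the integer points of $[-Y/2,Y/2)^t$. For $\varphi\in\ell^2(\Z)$ define a function on $\Gamma$ by
\begin{equation}\label{eq:T}
T_X\varphi(y)=w_X(y)\varphi(\theta(y)),\qquad w_X(y)=\prod_{i=1}^t\max\Big(0,1-\frac{|y_i|}X\Big).
\end{equation}
Then
$$\wh{T_X\varphi}(\xi)=\int_0^1\wh\varphi(\alpha)\kappa(\alpha,\xi)\,d\alpha,\qquad\kappa(\alpha,\xi)=\E_y\,w_X(y)e(\alpha\theta(y))\overline{\xi(y)}.$$
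Here $\kappa\ge0$ by the positivity of the Fej\'er kernel, and $\sum_\xi\kappa(\alpha,\xi)=1$. It follows that $\|T_X\varphi\|_W\le\|\wh\varphi\|_{L^1}$ and that $T_X$ preserves the relation $\preceq$. By Minkowski's inequality, it also preserves the second inequality in \eqref{eq:square}.

\section{Proofs}\label{sec:proofs}

\subsection{Superposition of test functions}
Let $\Gamma$ be a finite abelian group. A \emph{$B$-test function} is a product $\nu=u_1u_2$ of real functions on $\Gamma$ with $\|u_i\|_2\le1$ and $\|u_i\|_W\le B$. Such a function satisfies $|\wh\nu|\le\|\nu\|_1\le1$.
\begin{lem}\label{lem:super}
Let $B\ge3$ and $V\ge1$, and let $q\le B$ be a positive integer with $|\Gamma|\ge B^{7q}$. Suppose that $\wh h\ge0$, $h(0)\le B$, and $|h(y)|\le V$ for $y\ne0$. Then any $B$-test functions $\nu,\nu_1,\dots,\nu_q$ satisfy
\begin{align}
\sum_\eta\wh h(\eta)\max_{1\le i\le q}|\wh\nu_i(\eta)|&\le6V,\label{eq:super1}\\
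\sum_{\eta:\ |\wh\nu(\eta)|\le q^{-3/2}}\wh h(\eta)|\wh\nu(\eta)|&\le\frac{28V}{\sqrt q}.\label{eq:super2}
\end{align}
\end{lem}
\begin{proof}
For a probability distribution $\pi$ on the dual group, consider the Hellinger affinity
$$A_\pi(\eta)=\sum_\xi\sqrt{\pi(\xi)\pi(\xi+\eta)}=A_\pi(-\eta).$$
These are the Fourier coefficients of $|\Omega|^2$, where $\Omega=\sum_\xi\sqrt{\pi(\xi)}\,\xi$. We have $\E|\Omega|^2=1$ and $|\Omega(0)|^2\le|\supp\pi|$. So if $|\supp\pi|\le B^{6q}$, then
\begin{equation}\label{eq:aff0}
\sum_\eta\wh h(\eta)A_\pi(\eta)=\E\,h|\Omega|^2\le V+\frac{B^{6q+1}}{|\Gamma|}\le2V.
\end{equation}

We need two facts about convolution:
\begin{align}
A_{\pi*\pi'}(\eta)&\ge A_\pi(\eta),\label{eq:aff1}\\
A_{\pi^{*q}}(\eta)&\ge\tfrac16\sqrt q\,A_\pi(\eta)\qquad\text{if }A_\pi(\eta)\le1/q.\label{eq:aff2}
\end{align}
By the Cauchy--Schwarz inequality, the affinity $\sum\sqrt{PP'}$ of two distributions does not decrease when both are pushed forward by the same map. We use the map which adds the coordinates of a tuple. The choice $P=\pi\otimes\pi'$ and $P'=\pi(\cdot+\eta)\otimes\pi'$ gives \eqref{eq:aff1}.

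For \eqref{eq:aff2}, let $S=\{\xi:\pi(\xi+\eta)\ge\pi(\xi)\}$. After replacing $\eta$ by $-\eta$ if necessary, the terms with $\xi\in S$ make up at least half of $A_\pi(\eta)$. Also $\pi(S)\le A_\pi(\eta)\le1/q$. Take $P=\pi^{\otimes q}$ and
$$P'(\xi_1,\dots,\xi_q)=\frac1q\sum_{i=1}^qP(\xi_1,\dots,\xi_i+\eta,\dots,\xi_q).$$
Their images are $\pi^{*q}$ and $\pi^{*q}(\cdot+\eta)$. In $\sum\sqrt{PP'}$ we keep only the tuples with exactly one coordinate in $S$, and only the corresponding term of $P'$. This yields
$$A_{\pi^{*q}}(\eta)\ge q\cdot\frac1{\sqrt q}\cdot\frac{A_\pi(\eta)}2\Big(1-\frac1q\Big)^{q-1}\ge\frac{\sqrt q}{2e}A_\pi(\eta),$$
which proves \eqref{eq:aff2}.

Now let $\nu=u_1u_2$ be a $B$-test function. Form $u_i'$ from $u_i$ by deleting all Fourier coefficients of modulus less than $B^{-4}$. At most $B^5$ coefficients remain, and $\|u_i-u_i'\|_2^2\le B^{-3}$. Choose a probability distribution $\pi$ on at most $B^6$ points such that $2\pi(\xi)\ge|\wh{u_1'}(\xi)|^2+|\wh{u_2'}(-\xi)|^2$. Then
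\begin{equation}\label{eq:aff3}
|\wh\nu|\le|\wh{u_1'}|*|\wh{u_2'}|+\|\nu-u_1'u_2'\|_1\le2A_\pi+2B^{-3/2}.
\end{equation}
When summed against $\wh h$, the last term contributes at most $2B^{-1/2}\le2q^{-1/2}$.

Let $\pi_i$ be associated with $\nu_i$ in this way. By \eqref{eq:aff1}, each $A_{\pi_i}$ is at most $A_{\pi_1*\dots*\pi_q}$. So \eqref{eq:super1} follows from \eqref{eq:aff3} and \eqref{eq:aff0}.

In \eqref{eq:super2}, the $\eta$ with $A_\pi(\eta)\le1/q$ contribute at most $(24V+2)q^{-1/2}$, by \eqref{eq:aff3}, \eqref{eq:aff2} and \eqref{eq:aff0}. The sum of $\wh h$ over the remaining $\eta$ is at most $2Vq$ by \eqref{eq:aff0}, so these contribute at most $2Vq^{-1/2}$.
\end{proof}

\subsection{The divisors in a box}
Put $t=\lceil\lambda\ell^2\rceil$ and $L=N^3$. By \eqref{eq:sizes}, both $(32t)^t$ and $2tD$ are at most $N$. We call a homomorphism $\theta:\Z^t\to\Z$ \emph{admissible} if $\theta(v)\ne0$ whenever $0<\|v\|_\infty\le L$.
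\begin{lem}\label{lem:box}
Let $\theta$ be admissible, with image $b\Z$ where $b\ge1$. There is a set $\mathcal Q$ of at most $\log^4n$ primes such that all but at most $N^{-2}L^t$ of the integer vectors $v\in[1,L]^t$ have the following property: if $d\le D$ and $F(\theta(v)/d)\ne0$, then each prime factor of $d$ lies in $\mathcal Q$ or divides $\theta(v)/b$.
\end{lem}
\begin{proof}
Call an integer $x$ \emph{dense} if $F(x+\theta(y))\ne0$ for at least $N^{t-3}$ vectors $y\in\{0,\dots,N-1\}^t$. Consider the fractions $x/b$ for which $x$ is dense and the reduced denominator is at most $D$. Let $\mathcal Q$ be the set of primes dividing one of these denominators.

We first verify the property. For each $d\le D$, cover the integer points of $[1,L]^t$ by disjoint cells $v_0+d\{0,\dots,N-1\}^t$ of total size at most $(L+dN)^t\le2L^t$. If a point $v=v_0+dy$ of a cell satisfies $F(\theta(v)/d)\ne0$, then $x=\theta(v_0)/d$ is an integer and $F(x+\theta(y))\ne0$. We discard such points $v$ when $x$ is not dense. Over all cells and all $d$, this removes at most $2DN^{-3}L^t\le N^{-2}L^t$ points.

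Suppose that $v$ remains, that $d\le D$, and that $F(\theta(v)/d)\ne0$. Then $(\theta(v)/b)/d$ is congruent modulo $1$ to $x/b$ for a dense $x$, and its denominator divides $d$. Any prime factor of $d$ which does not divide $\theta(v)/b$ divides this denominator, and so lies in $\mathcal Q$.

It remains to bound $|\mathcal Q|$. By Lemma~\ref{lem:denom}, there are dense integers $x_1,\dots,x_J$ which are dissociated modulo $b$, with $J\ge|\mathcal Q|/\log_2D$. Let $g_j$ and $h$ be given by Lemma~\ref{lem:classes}. We use \eqref{eq:T} on $\Gamma=(\Z/8tN\Z)^t$, with the homomorphism $\theta/b$, and set
$$G_j=T_{4tN}\,g_j,\qquad h_0=T_{4tN}\,h,\qquad u_j=T_{2N}\big(F(x_j+b\,\cdot)\big).$$
We have $h_0(0)\le K+1$. Since $\theta$ is admissible, Lemma~\ref{lem:pointwise}(i) shows that $|h_0(y)|\le V$ for $y\ne0$, where $V\asymp r\lambda$.

By Lemma~\ref{lem:H} we have $\|u_j\|_W\le K^2$. As $x_j$ is dense,
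$$\|u_j\|_2^2\ge4^{-t}N^{t-3}(8tN)^{-t}\ge N^{-4}.$$
Hence $\nu_j=u_j^2/\|u_j\|_2^2$ is a $B$-test function with $B=N^3$. Put $q=\lceil49V\rceil$. Then $t\ge21q$, so Lemma~\ref{lem:super} applies to $h_0$.

On the support of $u_j$ we have $w_{4tN}\ge(1-\frac1{2t})^t\ge\frac12$. Since $g\ge F$, it follows that $G_j\ge\frac12$ there. Therefore
$$\tfrac12\le\E\,G_j\nu_j\le\sum_\xi|\wh G_j(\xi)||\wh\nu_j(\xi)|.$$
Let $E_j$ be the set of $\xi$ with $|\wh G_j(\xi)|>\wh h_0(\xi)/(24V)$. By \eqref{eq:super1}, the $\xi\notin E_j$ contribute at most $\frac14$ to the last sum. Since $G_j\preceq h_0$, we get
\begin{equation}\label{eq:Ej}
\sum_{\xi\in E_j}\wh h_0(\xi)|\wh\nu_j(\xi)|\ge\tfrac14.
\end{equation}
Moreover, $\sum_j|\wh G_j|^2\ll\wh h_0^{\,2}\log n$ by \eqref{eq:square}. So each $\xi$ lies in at most $m$ of the sets $E_j$, where $m\asymp V^2\log n$.

Suppose that $J\ge2mq$. Choose $j_1,\dots,j_q$ independently and uniformly from $\{1,\dots,J\}$. For fixed $\xi$, consider the event that $\xi\in E_{j_i}$ for exactly one $i$. It shows that the expectation of $\max_i|\wh\nu_{j_i}(\xi)|$ is at least
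$$\Big(1-\frac mJ\Big)^{q-1}\frac qJ\sum_{j:\ \xi\in E_j}|\wh\nu_j(\xi)|\ge\frac q{2J}\sum_{j:\ \xi\in E_j}|\wh\nu_j(\xi)|.$$
We multiply by $\wh h_0(\xi)$, sum over $\xi$ and use \eqref{eq:Ej}. For some choice of the indices this gives
$$\sum_\xi\wh h_0(\xi)\max_i|\wh\nu_{j_i}(\xi)|\ge\frac q8>6V,$$
contrary to \eqref{eq:super1}. Thus $J<2mq$, and $|\mathcal Q|\ll V^3\log n\log D\ll\log^3n$.
\end{proof}

\subsection{The choice of a progression}
\begin{proof}[Proof of Lemma~\ref{lem:line}]
Let $A=\supp F$, so that $|A|\ge2n/r$. By H\"older's inequality and Lemma~\ref{lem:H},
$$\|\wh F\|_{L^4}^4\ge\frac{\|\wh F\|_{L^2}^6}{\|\wh F\|_{L^1}^2}\ge\frac{|A|^3}{K^4}.$$
So $A$ contains at least $|A|^3/(rK)^4$ additive quadruples. Apply Theorem~\ref{thm:bsg} and then Theorem~\ref{thm:rag}. We obtain a number $\omega\ll\lambda\ell$, a convex progression $P=\chi(Q\cap\Z^s)$ with $s\le\omega$, and an integer $x_0$ such that
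$$|P|\ge e^{-\omega}K^{-O(1)}n,\qquad|A\cap(x_0+P)|\ge e^{-2\omega}|P|.$$

Write $P_\rho=\chi(\rho Q\cap\Z^s)$. A maximal subset of $\rho'Q\cap\Z^s$ which is $\rho$-separated in the norm defined by $Q$ has at most $(1+2\rho'/\rho)^s$ elements, by comparison of volumes. Hence $|P_{\rho'}|\le(1+2\rho'/\rho)^s|P_\rho|$. In particular $|P_2|\le5^\omega|P|$. For $\rho=1/(tLN)$ we find from \eqref{eq:sizes} that
$$|P_\rho|\ge N^{-5\omega}|P|\ge\sqrt n>(2L+1)^t.$$
We can therefore choose $z_1,\dots,z_t\in P_\rho$ one after another so that $\theta(v)=\sum v_iz_i$ is admissible, since at most $(2L+1)^t$ values are forbidden at each step. Let $b\Z$ be the image of $\theta$.

Choose an integer vector $v\in[1,L]^t$ uniformly at random. As $\theta/b$ is surjective, a given prime $p\le D$ divides $\theta(v)/b$ with probability at most $1/p+1/L\le2/p$. So with probability at least $\frac12$, no more than $\log n$ primes $p\le D$ divide $\theta(v)/b$.

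Apply Lemma~\ref{lem:box} to each of the admissible maps $k\theta$, $1\le k\le N$. The image of $k\theta$ is $kb\Z$, so the quotient appearing in that lemma is always $\theta(v)/b$. The probability that $v$ is exceptional for some $k$ is at most $1/N$. Hence there is a $v$ such that, with $z=\theta(v)$, all of $z,2z,\dots,Nz$ satisfy the hypothesis of Lemma~\ref{lem:pointwise}(ii). Since $|H|$ is even, we get $|H(kz)|\le R$ for $1\le|k|\le N$.

Finally, $kz\in P$ for $|k|\le N$ by the choice of $\rho$. Thus
$$\sum_{x\in x_0+P_2}\#\{0\le k<N:x+kz\in A\}\ge N|A\cap(x_0+P)|,$$
and one term of this sum is at least $5^{-\omega}e^{-2\omega}N\ge N/D$.
\end{proof}

\subsection{Majorants of integer-valued functions}
\begin{proof}[Proof of Lemma~\ref{lem:nomajorant}]
Suppose that $|\Psi(k)|\le R$ for $1\le|k|\le N$. We use \eqref{eq:T} in dimension one, with $\theta$ the identity, $X=N$ and $\Gamma=\Z/4N\Z$. Write $T=T_N$, $w=w_N$ and $h=T\Psi$, and put
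$$J=\lceil R^7\rceil,\qquad B=D^{3J}.$$
Lemma~\ref{lem:super} applies to $h$ with $V=R$ and any $q\le J$.

For a finitely supported real function $\varphi$ on $\Z$, let $\varphi_x=\varphi(x+\cdot)$ and $\Delta_x\varphi=\varphi_x-\varphi$. For a set $\cG$ of characters of $\Gamma$, define
$$\|\varphi\|_{\cG}=\max_{x\in\Z}\sum_{\xi\in\cG}|\wh{T\varphi_x}(\xi)|,\qquad\delta(\varphi)=\max_{x\in\Z}\frac1N\sum_{0\le k<N}\varphi_x(k)^2.$$
The first quantity is a translation invariant seminorm. By the Cauchy--Schwarz inequality and Parseval's identity,
\begin{equation}\label{eq:CS}
\|\varphi\|_{\cG}^2\le|\cG|\,\delta(\varphi).
\end{equation}

\medskip\noindent\emph{Step 1: a test function.} Suppose that $\varphi$ is integer-valued, that $\varphi\preceq2\Psi$, and that $\delta=\delta(\varphi)\ge D^{-5J}$. We claim that there is a $B$-test function $\nu$ for which $\cG=\{\xi:|\wh\nu(\xi)|\ge R^{-5}\}$ satisfies
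\begin{equation}\label{eq:step1}
\|\varphi\|_{\cG}\ge\frac1{32},\qquad|\cG|\le\frac{D^4}\delta,\qquad\|\nu\|_\infty\le D^{6J}.
\end{equation}
Choose $x$ to maximise $S=\sum_{|k|\le N/2}\varphi_x(k)^4$, and put
$$u_1=T\varphi_x,\qquad u_2=T(\varphi_x^2),\qquad\nu=\frac{u_1u_2}{\|u_2\|_2^2}.$$
Since $\varphi$ is integer-valued, we have $\|u_1\|_2\le\|u_2\|_2$ and $\|u_2\|_2^2\ge S/(16N)\ge\delta/16$. Also $\|\varphi\|_\infty\le\|\wh\varphi\|_{L^1}\le2D$, which gives $\|u_i\|_W\le4D^2$. Hence $\nu$ is a $B$-test function with $\|\nu\|_2^2\le\|\nu\|_\infty\le128D^3/\delta$. The last two bounds in \eqref{eq:step1} follow, the one for $|\cG|$ by Parseval's identity.

The support of $w$ is covered by two translates of $\{k:|k|\le N/2\}$. By the choice of $x$,
$$\sum_\xi|\wh u_1(\xi)||\wh\nu(\xi)|\ge\E\,u_1\nu=\frac{\sum_kw(k)^3\varphi_x(k)^4}{\sum_kw(k)^2\varphi_x(k)^4}\ge\frac{S/8}{2S}=\frac1{16}.$$
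We have $u_1\preceq2h$. By \eqref{eq:super2} with $q=\lceil R^3\rceil$, the $\xi\notin\cG$ contribute at most $56R^{-1/2}\le\frac1{32}$. As $|\wh\nu|\le1$, this proves \eqref{eq:step1}.

\medskip\noindent\emph{Step 2: an almost period.} We shall construct integer-valued functions $\varphi^{(1)},\dots,\varphi^{(J)}$ with
$$\varphi^{(j)}\preceq2\Psi,\qquad\delta(\varphi^{(j)})\ge D^{-5j},$$
starting from $\varphi^{(1)}=\Phi$. Suppose that the first $j\le J$ have been found. Let $\nu_i$ and $\cG_i$ be attached to $\varphi^{(i)}$ by Step~1, and let $\cU_j=\cG_1\cup\dots\cup\cG_j$. By \eqref{eq:step1} and \eqref{eq:super1},
\begin{equation}\label{eq:U}
|\cU_j|\le2D^{5j+4},\qquad\sum_{\xi\in\cU_j}\wh h(\xi)\le6R^6.
\end{equation}
We claim that some integer $s\ge1$ satisfies
\begin{equation}\label{eq:period}
\|\Delta_s\Phi\|_{\cU_j}\le\frac1{128}.
\end{equation}

Take $p=6J\log D$. Then $\|\nu_i\|_{p/(p-1)}\le\|\nu_i\|_\infty^{1/p}\le e$. By Theorem~\ref{thm:rudin}, a maximal dissociated subset of $\cG_i$ has $O(R^{10}J\log D)$ elements (this is Chang's lemma). The union $\Lambda$ of these subsets has at most $m=R^{25}\log D$ elements. By maximality, each member of $\cU_j$ is a combination of elements of $\Lambda$ with coefficients $0,\pm1$. Dirichlet's theorem provides an integer $s$ with
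$$1\le s\le\lceil2\pi mR^7\rceil^m\le D^{2R^{26}}\le ND^{-3}$$
such that $|\xi(s)-1|\le1/(mR^7)$ on $\Lambda$. Hence $|\xi(s)-1|\le R^{-7}$ on $\cU_j$.

For every $x$ we have the identity
$$w\,\Delta_s\Phi_x=\Delta_s(w\Phi_x)-(\Delta_sw)\Phi_{x+s}.$$
All terms are supported in $(-2N,2N)$, so we may regard them as functions on $\Gamma$. The first term on the right has Fourier coefficients of modulus at most $|\xi(s)-1|\wh h(\xi)$. By \eqref{eq:U}, their sum over $\cU_j$ is at most $6/R$.

For the second term, write $\Delta_sw=N^{-1}(\Delta_s1_I)*1_{-I}$, where $I=\{0,\dots,N-1\}$. After multiplication by $e(\alpha\,\cdot)$, this is still $N^{-1}$ times a convolution of two functions with $\ell^2$ norms $\sqrt{2s}$ and $\sqrt N$. So $\|(\Delta_sw)e(\alpha\,\cdot)\|_W\le\sqrt{2s/N}$ for every $\alpha$. Integrating against $\wh{\Phi_{x+s}}(\alpha)$ gives
$$\|(\Delta_sw)\Phi_{x+s}\|_W\le D\sqrt{2s/N}\le\sqrt{2/D}.$$
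This proves \eqref{eq:period}.

\medskip\noindent\emph{Step 3: the next function.} Let $j<J$, and consider the numbers $\|\Delta_{is}\Phi\|_{\cU_j}$ for $i=0,1,2,\dots$. The first is zero. By \eqref{eq:period} and translation invariance, consecutive ones differ by at most $\frac1{128}$. Since $\Phi$ has finite support, they are eventually at least $\|\Phi\|_{\cG_1}\ge\frac1{32}$. So for some $i$, the function $\varphi^{(j+1)}=\Delta_{is}\Phi$ satisfies
\begin{equation}\label{eq:between}
\frac1{128}\le\|\varphi^{(j+1)}\|_{\cU_j}\le\frac1{64}.
\end{equation}
This function is integer-valued and has the majorant $2\Psi$. By \eqref{eq:CS}, \eqref{eq:U} and the lower bound in \eqref{eq:between},
$$\delta(\varphi^{(j+1)})\ge2^{-15}D^{-5j-4}\ge D^{-5(j+1)},$$
so the construction continues.

By \eqref{eq:step1} and the upper bound in \eqref{eq:between}, we have $\|\varphi^{(j+1)}\|_{\cU_{j+1}\setminus\cU_j}\ge\frac1{64}$. The sum of $\wh h$ over $\cU_{j+1}\setminus\cU_j$ is therefore at least $\frac1{128}$. Adding these estimates, we obtain
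$$\sum_{\xi\in\cU_J}\wh h(\xi)\ge\frac{J-1}{128}>6R^6,$$
which contradicts \eqref{eq:U}.
\end{proof}

\subsection{Main proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:assume}. Take $x$ and $z$ from Lemma~\ref{lem:line}, and let $\Phi(k)=F(x+kz)$ and $\Psi(k)=H(kz)$. The function $\Phi$ is integer-valued, has finite support, and is nonzero at $N/D$ or more points of $[0,N)$. By Lemma~\ref{lem:H} and \eqref{eq:restrict}, we have $\Phi\preceq\Psi$ and $\Psi(0)\le K^2\le D$. By \eqref{eq:sizes}, we have $\log\log D\le R\le\log D$.

Lemma~\ref{lem:nomajorant} now gives a $k$ with $1\le|k|\le N$ and $|H(kz)|>R$, contrary to Lemma~\ref{lem:line}. So \eqref{eq:assume} is false, which means that $\log M(a_1,\dots,a_n)>e^\lambda$. The case $r=1$ gives the bound for $f_*(n)$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{The order of $\log f_*(n)$}
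In view of \eqref{eq:upper} and the recent work on Chowla's problem, we expect that $\log f_*(n)\ge n^c$ for some $c>0$. We have not proved this. Our argument needs $\log n$ to exceed $\lambda^2$ for two reasons. In Lemma~\ref{lem:box} we superpose about $\lambda$ test functions in order to overcome the bound $g\ll r\lambda$, and each of them costs a power of $K$. In Lemma~\ref{lem:line} we shrink a progression of dimension about $\lambda$ by a power of $K$ in each direction. Both losses would have to be reduced to improve the exponent $1/2$. That exponent also depends on the nearly polynomial bounds in Theorem~\ref{thm:rag}, which we take from a preprint.

\subsection{Repeated frequencies}
With $r=(\log n)^{1/100}$, Theorem~\ref{thm:main} gives $\log M\ge\exp((\log n)^{1/25})$. So for large $n$, a product attaining \eqref{eq:BK} must repeat some frequency more than $(\log n)^{1/100}$ times. The construction of Belov and Konyagin has multiplicities $O(\log^3n)$. The least multiplicity which permits a bound of the form \eqref{eq:BK} thus lies between two powers of $\log n$. We have not tried to optimise the lower exponent.

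\end{document}
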